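\documentclass[11pt]{article}
\usepackage[a4paper,margin=0.96in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Full}{\mathrm{Full}}
\newcommand{\Calm}{\mathrm{Calm}}

\title{Asynchronous Collective Tree Exploration:\\ Randomness Breaks the $\log^2 k$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In collective tree exploration, $k$ robots start at the root of an unknown tree with $n$ nodes and depth $D$ and have to visit every node. In the asynchronous version, an adversary decides which robot moves at each step. The deterministic competitive ratio of this version is $\Theta(\log^2 k)$, and Cosson and Massoulié conjectured that randomization does not help. We show that it does help against an adversary who cannot see the random bits. We give an algorithm that, for every tree and every schedule, finishes in $\Ocal(n\log^{1/2}k+kD\log^{3/2}k)$ moves in expectation. It is therefore $\Ocal(\log^{3/2}k)$-competitive. It uses randomness only to partition the robots into small teams. We then show that the exponent $3/2$ is optimal: on a uniformly random binary tree, every algorithm loses a factor $\Omega((\log k/\log\log k)^{3/2})$, even when the robots move synchronously. The randomized competitive ratio of asynchronous exploration is thus $(\log k)^{3/2+o(1)}$.
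\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
Collective tree exploration (CTE) asks how fast $k$ robots can visit all nodes of a tree that they discover as they go \cite{FGKP06}. In the original \emph{synchronous} model, every robot may cross one edge per round. With a map, a tree with $n$ nodes and depth $D$ takes $\Theta(n/k+D)$ rounds. The competitive ratio is the factor lost for lack of a map.

The best known algorithms come from a harder model, asynchronous collective tree exploration (ACTE) \cite{C24}. Here the robots move one at a time, in an order chosen by an adversary. An algorithm is $c(k)$-competitive if it always finishes within
\[
c(k)\,(n+kD)\quad\text{moves}.
\]
Cosson and Massoulié determined the deterministic ratio of ACTE. They proved a lower bound of $\Omega(\log^2k)$ in \cite{CM25} and a matching upper bound in \cite{CM26}. In \cite{CM25} they also conjectured that randomization cannot improve the competitive ratio of collective exploration.

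\paragraph*{Main results.} We study randomized algorithms against the \emph{oblivious} adversary, which is the usual one in randomized competitive analysis. It knows the algorithm and fixes both the tree and the order of the moves, without seeing the random bits. The order is arbitrary and unknown to the robots. For deterministic algorithms this adversary is as strong as an omniscient one, so the $\Omega(\log^2k)$ bound applies to it.

In the first part of the paper, we give a randomized ACTE algorithm with competitive ratio $\Ocal(\log^{3/2}k)$. Hence the conjecture is false for the oblivious adversary. We make no claim about an adversary who sees the random bits.

In the second part, we show that the exponent $3/2$ cannot be improved. The hard instance is a uniformly random binary tree with $k^2$ internal nodes, explored synchronously. A gap of $(\log\log k)^{3/2}$ remains between the two bounds. Table~\ref{tab} summarizes the situation.

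\begin{table}[h]
\centering
\begin{tabular}{||c|c c||}
\hline
Competitive ratio of ACTE & Lower bound & Upper bound\\
\hline
Deterministic algorithms & $\Omega(\log^2k)$ \cite{CM25} & $\Ocal(\log^2k)$ \cite{CM26}\\
Randomized algorithms & $\Omega((\log k/\log\log k)^{3/2})$ & $\Ocal(\log^{3/2}k)$\\
\hline
\end{tabular}
\caption{Bounds with unrestricted communication. The second row is proved in this paper. Both of its entries also hold in the synchronous model.}
\label{tab}
\end{table}

\paragraph*{Conceptual takeaway.} Randomness can replace synchrony. We show that a deterministic rule can confine all costs beyond $\log^{3/2}k$ to a small, changing fraction of the robots. An adversary who knows which robots these are can give them all the moves. A synchronous schedule forbids this. So does hiding the role of each robot behind a random partition, even if the speeds vary wildly over time.

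\paragraph*{Related works.} Fraigniaud, G\k{a}sieniec, Kowalski and Pelc introduced CTE and gave an $\Ocal(k/\log k)$-competitive algorithm \cite{FGKP06}. The ratio was lowered in \cite{C24}, then to $\Ocal(\sqrt k)$ in \cite{CM24}, and then to $\Ocal(\log^2k)$ in \cite{CM26}. The last bound is the best published one in both models (see also \cite{CHMV26}). The best published synchronous lower bound is $\Omega(\log k/\log\log k)$ \cite{DLS07,DMNSS20}. Randomized lower bounds for multi-robot exploration, not exceeding this order, were given by Ortolf and Schindelhauer \cite{OS12}. The asynchronous lower bound of \cite{CM25} is derived from that of \cite{BCR23} for layered graph traversal. Its schedule depends on the positions of the robots, so it does not apply to our setting.

Our algorithm takes three ingredients from earlier work. The evolving weighted tree comes from the tree-mining game \cite{C24,CM24}. The power regularizer with exponent $1+\Theta(1/\log k)$ and the repair rule that rounds a flow come from \cite{CM26}. Moving only when a drop in potential pays for the move is the principle of \cite{CM24}, and a similar update appears in \cite{CM25}. We add a tolerance that depends on the local load, an analysis that separates two kinds of movement, and the random teams. Two of our estimates have analogues elsewhere. A square root of the entropy also governs the variation of martingales of probabilities \cite{N13}. The trade-off in our lower bound is the one behind the exponent $2/3$ for proportional transaction costs \cite{R04}.

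\paragraph*{Outline of the paper.} Section~\ref{sec:background} gives background and an overview of the proofs. Section~\ref{sec:results} states the model and the theorems. Section~\ref{sec:algo} presents the algorithm, whose deterministic core is described and analyzed in Appendix~\ref{ap:rule}. Section~\ref{sec:lb} proves the lower bound, using a lemma on random trees from Appendix~\ref{ap:random}.

\section{Background and technical overview}\label{sec:background}

\subsection{Notation and definitions}
\textit{Trees.} The tree to be explored is $T$. It has root $r$, $n$ nodes, depth $D\ge1$ and distance $d(\cdot,\cdot)$. The subtree formed by a node $v$ and its descendants is $T_v$. The \emph{height} of $v$ is the depth of $T_v$.

\textit{Metric trees.} A \emph{metric tree} is a finite rooted tree with positive edge lengths in which the root has one child, and every other internal node, called a \emph{junction}, has two. We view its edges as segments made of \emph{points}, and a junction belongs to the edge above it. A \emph{branch} of a junction is one of its two child edges together with everything below that edge. Integrals over a metric tree are with respect to length, and $\int_u^v$ is the integral along the path from $u$ to $v$. An \emph{antichain} is a set of points none of which is above another.

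\textit{Flows.} A \emph{flow} $y$ of value $m$ puts nonnegative masses with sum $m$ on the leaves of a metric tree. For a point $u$, we write $y_u$ for the total mass of the leaves at or below $u$.

\subsection{Background on the power regularizer}\label{sec:power}
We recall the flow used in \cite{CM26}. Fix $p>1$ and let $\gamma=1/p$. The \emph{energy} of a flow $y$ is $\int y^{1+\gamma}$. The \emph{ideal flow} $x$ is the flow of value $m$ with least energy, and $E$ denotes its energy. By first-order optimality, $x$ is positive and the \emph{voltage}
\[
U_u=\int_u^\ell x^\gamma
\]
is the same for all leaves $\ell$ below $u$. The \emph{resistance} $R_u$ is the least energy of a unit flow in the part of the tree below $u$. The energy of $x$ below $u$ equals $x_uU_u$. By homogeneity it also equals $x_u^{1+\gamma}R_u$, so
\begin{equation}\label{eq:ohm}
U_u=x_u^\gamma R_u .
\end{equation}
Going up an edge adds its length to the resistance. The two branches of a junction have the same voltage at their top. If their resistances are $R_1$ and $R_2$, they therefore share the flow in proportion to $R_1^{-p}$ and $R_2^{-p}$, and the junction has resistance $(R_1^{-p}+R_2^{-p})^{-\gamma}$. The fraction of $x$ that enters a branch is called its \emph{share}.

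\subsection{Technical overview}
\paragraph{First part of the paper: the algorithm.} Take $p=\Theta(\log k)$. As the tree is explored, following the ideal flow costs $\Ocal(p^2)$ per robot and per unit of depth. We follow a \emph{lazy flow} instead, which tolerates a relative imbalance $\delta$ at each junction. As long as it stays below a constant multiple of the ideal flow, it costs only $\Ocal(p/\delta)$.

Along the worst path from the root, the imbalances add up to $\delta p$. This seems to force $\delta\approx1/p$, which gives $p^2$ again. Along a typical path, however, they form a martingale and add up to only $\delta\sqrt p$. We therefore take $\delta\approx1/\sqrt p$, and lower the tolerance to about $1/p$ in the few places where the imbalances have accumulated. Robots in those places move more, but they are few, and their extra movement causes little net displacement.

It remains to stop the adversary from giving all the moves to these robots. We form random teams of $\sqrt{\log k}$ robots with a common target. Consider a period in which a team is in an expensive place. Apart from a small set of moves, we show that all members but one together receive at most a constant times the team's fair number of moves. The remaining member may pay the full rate $\log^2k$. Spread over the team, this is $\log^{3/2}k$ per robot.

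\paragraph{Second part of the paper: lower bound.} In a uniformly random tree, the number of discovered but unvisited nodes of a subtree performs a random walk, whatever the algorithm does. Suppose that it rises by a fraction $\delta$. A $c$-competitive algorithm has two options. It can leave the robots where they are, and the imbalance costs it a fraction $\delta^2$ of its efficiency. Or it can bring in robots, and their travel costs it a fraction $1/(c\delta)$. For $\delta=c^{-1/3}$ both losses equal $c^{-2/3}$. They occur at each of $\Theta(\log k)$ scales, and an entropy argument shows that they sum to $\Ocal(\log c)$. Hence $c^{2/3}\log c=\Omega(\log k)$.

\section{Results and extensions}\label{sec:results}

\subsection{Model and results}
All $k\ge2$ robots start at $r$. They communicate and compute without restriction. A \emph{schedule} is a sequence $i(1),i(2),\dots$ of robots. At step $t$, robot $i(t)$ \emph{visits} the node where it stands, which reveals the children of that node. It then moves to a neighbor chosen by the algorithm. The algorithm learns $i(t)$ only at step $t$, and it knows neither $n$ nor $D$. Its cost is the number of moves made until every node has been visited. A randomized algorithm is $c(k)$-competitive if, for every tree and every schedule, its expected cost is at most $c(k)(n+kD)$.

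\begin{theorem}\label{th:upper}
There is a randomized ACTE algorithm whose expected cost, for every tree and every schedule, is
\[
\Ocal\big(n\log^{1/2}k+kD\log^{3/2}k\big).
\]
In particular, it is $\Ocal(\log^{3/2}k)$-competitive.
\end{theorem}

In the synchronous model, each robot crosses at most one edge per round, and a node is visited as soon as a robot reaches it. A \emph{binary tree} is an ordered tree in which each node has zero or two children.

\begin{theorem}\label{th:lower}
Let $T$ be a uniformly random binary tree with $k^2$ internal nodes. Every synchronous algorithm with $k$ robots, randomized or not, needs $\Omega\big(k(\log k/\log\log k)^{3/2}\big)$ rounds in expectation to explore $T$.
\end{theorem}

\subsection{Simple extensions}
\paragraph*{From random trees to the competitive ratio.} The tree of Theorem~\ref{th:lower} has $\Ebb[D]=\Ocal(k)$ \cite{FO82}, so $\Ebb[n/k+D]=\Ocal(k)$. Hence every randomized synchronous algorithm has ratio $\Omega((\log k/\log\log k)^{3/2})$. The same bound holds for ACTE, because on the round-robin schedule each block of $k$ steps can be simulated in one round.

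\paragraph*{Synchronous robots need no random bits.} In the synchronous model our algorithm can use teams of size one, and it then becomes deterministic. For every fixed $\varepsilon>0$, it finishes in
\begin{equation}\label{eq:sync}
(2+\varepsilon)\frac nk+\Ocal\big(D\log^{3/2}k\big)\quad\text{rounds}.
\end{equation}
We prove this at the end of Section~\ref{sec:algo}. So in the synchronous model the conjecture of \cite{CM25} is true up to a factor $\Ocal((\log\log k)^{3/2})$, in contrast with the asynchronous model.

\section{A randomized algorithm}\label{sec:algo}

\subsection{Target rules}
We first isolate the deterministic part of the algorithm.

\begin{definition}[Target rule]
A target rule for $m$ teams plays the following game on an unknown tree $T$. Some nodes are \emph{open}, initially none, and the rule knows the children of the open nodes. It gives each team a \emph{target}: a node that is not open, and that is the root or a child of an open node. It also labels each team \emph{calm} or \emph{restless}. Initially all teams are calm. An adversary repeatedly opens the target of some team, after which the rule updates all targets and labels. The game ends when every node is open.
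\end{definition}

The \emph{full length} of a play, denoted $\Full$, is the sum over all teams of the distances between consecutive targets. The \emph{calm length}, denoted $\Calm$, is the same sum after we delete from each team's sequence of targets the entries at which it is restless. The calm length thus charges a restless period only for its net displacement.

\begin{proposition}\label{prop:rule}
For every fixed $\varepsilon>0$ and every $m\ge1$, there is a deterministic target rule under which at most $\varepsilon m$ teams are restless at any time, and every play satisfies
\[
\Full\le 2n+\Ocal\big(mD\log^2(2m)\big),\qquad \Calm\le 2n+\Ocal\big(mD\log^{3/2}(2m)\big).
\]
\end{proposition}

This is the main technical result of the first part, and it is proved in Appendix~\ref{ap:rule}. It holds for every play. This matters because the play will depend on our random choices.

\subsection{Description and analysis}
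Let $K=\lceil\sqrt{\log k}\rceil$ and $m=\lceil k/K\rceil$. Add $mK-k$ imaginary robots that are never scheduled. The algorithm proceeds in \emph{runs}, and the $j$-th run lasts $2^j$ steps. At the start of a run, we draw a fresh uniformly random partition of the robots into $m$ teams of size $K$. We also start a new game, with no open node, using the rule of Proposition~\ref{prop:rule} with $\varepsilon=1/512$. A scheduled robot acts as follows.
\begin{enumerate}[label=R\arabic*.,itemsep=0em]
\item If it stands on the target of its team, it opens that node, and the rule updates the targets.
\item It moves one edge towards the target of its team.
\end{enumerate}
If the game ends, every node has been visited.

Consider a run of $N$ steps, numbered from $1$. Its schedule is fixed and does not depend on the partition. The \emph{teammates} of a robot are the other $K-1$ members of its team. Call step $t$ \emph{crowded} if it lies in an interval $I\subseteq\{1,\dots,N\}$ in which the teammates of $i(t)$ together receive more than $64|I|/m$ steps.

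\begin{lemma}\label{lem:crowded}
The expected number of crowded steps is at most $N/32$.
\end{lemma}
\begin{proof}
We use the covering argument behind the Hardy--Littlewood maximal inequality. For a set $S$ of robots, let $N_S$ be the number of steps it receives. Let $B(S)$ be the union of the intervals $I$ in which $S$ receives more than $64|I|/m$ steps. A minimal family of such intervals with union $B(S)$ covers each step at most twice. Hence $|B(S)|\le mN_S/32$. If $S$ is a uniformly random set of $K$ robots, then $\Ebb[N_S]=N/m$, so $\Ebb|B(S)|\le N/32$.

Now fix $t$. Remove $i(t)$ from $S$ if it is there, and otherwise remove a random element. The remaining set has the same law as the set of teammates of $i(t)$. Since $B(\cdot)$ is monotone, step $t$ is crowded with probability at most $\Pbb(t\in B(S))$. Summing over $t$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:upper}]
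Suppose that the game does not end during a run of $N$ steps. For a robot $i$, let $u_i(t)$ be its position and $v_i(t)$ the target of its team after step $t$. Put
\[
g_i(t)=d(u_i(t-1),v_i(t))-d(u_i(t-1),v_i(t-1))\le d(v_i(t-1),v_i(t)).
\]
At step $t$, the distance from robot $i$ to its target changes by $g_i(t)$, and then drops by one if $i=i(t)$. This distance starts at most $D$ and stays nonnegative. Therefore
\begin{equation}\label{eq:count}
N\le kD+\sum_i\sum_t g_i(t),
\end{equation}
where $i$ ranges over the real robots.

An \emph{episode} of a team is a maximal interval $I=[t_1,t_2]$ of steps after which the team is restless. Let $N_i(I)$ be the number of steps that a member $i$ receives in $I$. We have two bounds on $\sum_{t=t_1}^{t_2+1}g_i(t)$. The first is the distance travelled by the target during these steps. For the second, we telescope:
\begin{align}
\sum_{t=t_1}^{t_2+1}g_i(t)&=d(u_i(t_2),v_i(t_2+1))-d(u_i(t_1-1),v_i(t_1-1))+N_i(I)\nonumber\\
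&\le d(v_i(t_1-1),v_i(t_2+1))+2N_i(I).\label{eq:episode}
\end{align}
The distance in \eqref{eq:episode} is a term of $\Calm$. If $t_2=N$, we stop the sum at $N$ and bound that distance by $2D$. At each step not covered by these sums, the team is calm before and after, so $g_i(t)$ is again at most a term of $\Calm$.

If some member of the team has an uncrowded step in $I$, call one such member the \emph{leader} of the episode. The other members then receive at most $64|I|/m$ steps in $I$. If there is no leader, all steps of the team in $I$ are crowded. We use the first bound for leaders and \eqref{eq:episode} for everyone else. At most $\varepsilon m$ teams are restless at a time, so the episodes have total duration at most $\varepsilon mN$. If $N_{\rm cr}$ is the number of crowded steps, \eqref{eq:count} gives
\[
N\le 3kD+K\cdot\Calm+\Full+2\,(64\varepsilon N+N_{\rm cr}).
\]
By Lemma~\ref{lem:crowded} and Markov's inequality, $N_{\rm cr}\le N/8$ with probability at least $3/4$. In that case the last term is at most $N/2$. Proposition~\ref{prop:rule} then gives $N\le N_0$, for a deterministic quantity
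\[
N_0=\Ocal\big(Kn+KmD\log^{3/2}k+mD\log^2k\big)=\Ocal\big(n\log^{1/2}k+kD\log^{3/2}k\big).
\]
So each run longer than $N_0$ completes the exploration with probability at least $3/4$, whatever happened in earlier runs. The expected cost is $\Ocal(N_0)\sum_{j\ge0}2^j4^{-j}=\Ocal(N_0)$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:sync}]
Play a single game with $m=k$ teams of one robot. At the start of each round, open targets as long as some robot stands on its own. Then move every robot towards its target. Suppose that the game lasts more than $\tau$ rounds, and repeat the count above with rounds in place of steps and with no leaders. At most $\varepsilon k$ moves per round are made by restless robots, so $k\tau\le3kD+\Calm+2\varepsilon k\tau$. Taking $\varepsilon$ small gives \eqref{eq:sync}.
\end{proof}

\section{An improved lower bound}\label{sec:lb}

\subsection{Exploration of a random tree}
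Let $T$ be as in Theorem~\ref{th:lower}, so that $n=2k^2+1$. By conditioning on the random bits, we may assume that the algorithm is deterministic. We may also assume that it terminates on every such tree. Let $\tau$ be its number of rounds. We put
\[
c=\alpha\Big(\frac{\log k}{\log\log k}\Big)^{3/2},\qquad\delta=c^{-1/3},
\]
where $\alpha>0$ is a small constant chosen last. No other constant depends on $\alpha$, and $k$ is large.

A \emph{frontier node} is an unvisited node whose parent is visited. For a node $v$, list the nodes of $T_v$ in the order of their first visits, breaking ties from left to right. The \emph{walk} of $v$ starts at $Z_v(0)=1$. Its $i$-th step is $+1$ if the $i$-th node of the list is internal, and $-1$ if it is a leaf. If $i\ge1$ nodes of $T_v$ have been visited at the start of a round, then $T_v$ contains exactly $Z_v(i)$ frontier nodes.

\begin{definition}
Let $A>1$ be a constant, let $s\in[k^{1/4},k^{1/2}]$, and put $b=\lfloor\delta^2s^2\rfloor$. A node $v$ is \emph{$s$-typical} if $T_v$ has between $s^2$ and $2s^2$ internal nodes, the height of $v$ is in $(s/A,As]$, and $\max Z_v\le As$. A \emph{rise} of such a node is a set of $3b$ consecutive indices in $\{1,\dots,|T_v|-1\}$ on which $Z_v\ge s/A$, and such that
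\[
\min_{\text{last third}}Z_v\ \ge\ \max_{\text{first third}}Z_v+\delta s .
\]
\end{definition}

For each $s$-typical node, fix a largest family of disjoint rises. Only these rises are considered below, and $G(s)$ is their total number. Nodes of equal height have disjoint subtrees, so $G(s)\le As\cdot n/(3b)$. Hence the normalized count
\[
g(s)=\delta^2s\,G(s)/k^2
\]
is always at most $A$. The next lemma, proved in Appendix~\ref{ap:random}, says that rises are common.

\begin{lemma}\label{lem:rises}
There are absolute constants $A>1$ and $g_0>0$ such that $\Ebb[g(s)]\ge g_0$ for all large $k$ and all $s\in[k^{1/4},k^{1/2}]$.
\end{lemma}

The main technical result of this part says that a fast exploration cannot have many rises. It involves no probability.

\begin{proposition}\label{prop:lb}
There is a constant $Q>1$ with the following property. Let $s_j=k^{1/2}Q^{-j}$, and let $J=\Theta(\log k)$ be the number of $j\ge0$ with $s_j\ge k^{1/4}$. For every constant $A'$, every exploration with $\tau\le ck$ and $\max Z_r\le A'k$ satisfies
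\[
\sum_{j<J}\big(g(s_j)-g_0/2\big)\le\Ocal\big(c^{2/3}\log c\big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Let $\pi=g_0/(8A)$. As shown in Appendix~\ref{ap:random}, the law of $Z_r$ does not depend on the algorithm, and $\max Z_r/k$ converges in distribution. So we can fix $A'$ with $\Pbb(\max Z_r>A'k)\le\pi$.

Suppose that $\Pbb(\tau>ck)\le\pi$. The hypotheses of Proposition~\ref{prop:lb} then hold on an event of probability at least $1-2\pi$. The expectation of $g(s_j)-g_0/2$ restricted to this event is at least $g_0-2\pi A-g_0/2=g_0/4$. Hence
\[
Jg_0/4\le\Ocal(c^{2/3}\log c)=\Ocal(\alpha^{2/3}\log k),
\]
which is false for small $\alpha$. So $\Pbb(\tau>ck)>\pi$, and $\Ebb[\tau]\ge\pi ck$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lb}}
\paragraph{Potential.} We define three measures on pairs $(v,t)$, where $v$ is a node and $t\in\{1,\dots,\tau\}$ is a round.
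\begin{itemize}[itemsep=0em]
\item $W(v,t)$ is $1$ if $v$ is first reached in round $t$, and $0$ otherwise.
\item $H(v,t)$ is $1$ if $v$ is a frontier node at the start of round $t$, and $0$ otherwise.
\item $M(v,t)$ is the number of robots at $v$ at the end of round $t$.
\end{itemize}
We have $W\le H$ and $W\le M$. So for every set $B$ of pairs, the quantity
\[
f(B)=W(B)\ln\frac{M(B)H(B)}{W(B)^2}
\]
is nonnegative, with the convention that $f(B)=0$ if $W(B)=0$. The set of all pairs has $W=2k^2$, $M\le ck^2$ and $H\le A'ck^2$. Its value of $f$ is therefore $\Ocal(k^2\log c)$.

Fix $B$ with $W(B)>0$. On subsets of $B$, let $\bar M$ and $\bar H$ be $M$ and $H$ rescaled to have total mass $W(B)$. Let $\psi(a,a')=a\ln(a/a')-a+a'\ge0$, with $\psi(0,a')=a'$. Expanding the logarithms shows that, for every partition of $B$ into parts $P$,
\begin{equation}\label{eq:chain}
f(B)=\sum_Pf(P)+\sum_P\Big[\psi\big(W(P),\bar M(P)\big)+\psi\big(W(P),\bar H(P)\big)\Big].
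\end{equation}
We call the bracket the \emph{loss} of $P$. In particular, $f(B)$ is at least the sum of $f$ over any disjoint subsets of $B$.

\paragraph{Boxes.} Take $Q\ge A^2$, so that $s_j$-typical nodes have height in $(As_{j+1},As_j]$. For $j=0,1,\dots,J-1$ in turn, we will choose one height and \emph{select} the $s_j$-typical nodes of that height.

Each third of a rise of $v$ determines an interval of rounds: those at whose start the number of visited nodes of $T_v$ lies in that third. Call these intervals $I_1,I_2,I_3$, and call their union the \emph{span} of the rise. At most $As\le b/2$ nodes of $T_v$ are first reached in one round, so each of the three sets $T_v\times I_i$ has $W\ge b/2$. If $v$ is selected, the four moments between rounds that delimit these intervals are \emph{cuts} of $v$.

A \emph{box of level $j$} is a set $T_u\times I$. Here $T_u$ is a maximal subtree of height at most $As_j$, and $I$ is one of the intervals into which the rounds are divided by the cuts of the ancestors of $u$ selected at levels below $j$. Each box of level $j+1$ lies in a box of level $j$. Let $F_j$ be the sum of $f$ over the boxes of level $j$. Then
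\[
\Ocal(k^2\log c)\ge F_0\ge F_1\ge\dots\ge F_J\ge0.
\]
We will use the following consequence of \eqref{eq:chain}. If we partition the boxes of level $j$ without splitting any box of level $j+1$, then $F_j-F_{j+1}$ is at least the total loss of the parts.

\paragraph{Discarding a few rises.} Fix $j$, write $s=s_j$, and consider the rises of $s$-typical nodes. We discard two kinds.

First, discard a rise of $v$ if a cut of an ancestor of $v$, selected at some level $i<j$, falls strictly inside its span. At that moment $T_v$ has at least $s/A$ frontier nodes, while the subtree of the ancestor has at most $As_i$. So one cut accounts for at most $A^2s_i/s$ rises per height, and at most $A^3s_i$ rises in all. The nodes selected at level $i$ have disjoint subtrees, so they have $\Ocal(k^2/(\delta^2s_i^2))$ cuts. For a large enough constant $Q$, the number of rises discarded is thus at most
\[
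\Ocal(A^3)\sum_{i<j}\frac{k^2}{\delta^2s_i}\le\frac{g_0}{4}\cdot\frac{k^2}{\delta^2s}.
\]
For each remaining rise, the product of $T_v$ with the span lies in a single box $B$ of level $j$.

Second, discard the rise if $H(B)>Cc\,W(B)$, where $C$ is a large constant. Such boxes have total $W$ at most $A'k^2/C$. They therefore contain at most $A'k^2/(Cb)$ rises per height. There are at most $As$ heights, so for $C$ large we again discard at most $g_0k^2/(4\delta^2s)$ rises.

At least $(g(s)-g_0/2)\,k^2/(\delta^2s)$ rises remain. Let $\xi=\delta/(8A)$. Call a remaining rise \emph{balanced} if both $P=T_v\times I_1$ and $P=T_v\times I_3$ satisfy
\[
1-\xi\le\bar M(P)/\bar H(P)\le1+\xi,
\]
where the rescaling is that of the box containing them.

\paragraph{Balanced rises force travel.} Consider a balanced rise of $v$ in a box $B$, and let $\mu=M(B)/H(B)$. Let $\zeta$ be the maximum of $Z_v$ on the first third, so that $\zeta+\delta s\le As$. By averaging, some round of $I_1$ ends with at most $\mu(1+\xi)\zeta$ robots in $T_v$. Likewise, some round of $I_3$ ends with at least $\mu(1-\xi)(\zeta+\delta s)$ robots in $T_v$. The difference is at least $\mu(\delta s-2\xi As)\ge\mu\delta s/2$. A robot that enters $T_v$ ends that round at $v$. Hence
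\[
\bar M(\{v\}\times\text{span})\ \ge\ \frac{W(B)}{H(B)}\cdot\frac{\delta s}2\ \ge\ \frac{\delta s}{2Cc}=\frac{\delta^4s}{2C}.
\]
These sets are disjoint for distinct rises.

Split each box of level $j$ into two parts, according to whether the node has height greater than $As_{j+1}$. The part with the greater heights contains the sets just considered. Moreover $\psi(a,a')\ge a'/2-a$, because $a\ln(2a/a')\ge a-a'/2$. Let $n_j$ be the number of nodes with height in $(As_{j+1},As_j]$. We obtain
\begin{equation}\label{eq:bal}
F_j-F_{j+1}\ge\Omega(\delta^4s)\cdot\#\{\text{balanced rises}\}-n_j .
\end{equation}

\paragraph{Unbalanced rises lose entropy.} We now make the selection at level $j$. Choose the height with the most unbalanced rises, which has at least a fraction $1/(As)$ of them. Each such rise gives a set $P=T_v\times I_i$ with $|\bar M(P)/\bar H(P)-1|>\xi$. One of $\bar M(P)/W(P)$ and $\bar H(P)/W(P)$ then differs from $1$ by $\Omega(\delta)$. Since $\psi(a,\lambda a)=a(\lambda-1-\ln\lambda)$, the loss of $P$ is $\Omega(\delta^2)W(P)=\Omega(\delta^4s^2)$.

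These sets are disjoint, because the selected nodes have the same height. They split no box of level $j+1$, because their time intervals are delimited by cuts. Taking the rest of each box as one more part, we obtain
\begin{equation}\label{eq:unbal}
F_j-F_{j+1}\ge\Omega(\delta^4s)\cdot\#\{\text{unbalanced rises}\}.
\end{equation}

\paragraph{Summing over the scales.} By \eqref{eq:bal} and \eqref{eq:unbal}, there is a constant $c_1>0$ such that
\[
F_j-F_{j+1}+n_j\ \ge\ c_1\,\delta^2k^2\,\big(g(s_j)-g_0/2\big)\qquad\text{for all }j<J.
\]
The left-hand sides sum to at most $F_0+n=\Ocal(k^2\log c)$. Since $\delta^{-2}=c^{2/3}$, the proposition follows. \qed

\section{Conclusion}
Against an oblivious adversary, randomization lowers the competitive ratio of asynchronous collective tree exploration from $\Theta(\log^2k)$ to $(\log k)^{3/2+o(1)}$. Up to a factor $\Ocal((\log\log k)^{3/2})$, the worst tree under the worst schedule is then no harder than a uniformly random tree under the round-robin schedule.

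We leave three questions about the randomized asynchronous problem. The first is to close this remaining gap. The second concerns the coefficient of $n$. In Theorem~\ref{th:upper} it is of order $\sqrt{\log k}$, because teammates retrace each other's paths, and we do not know whether $2n+o(\log^2k)\,kD$ moves can be achieved. The third is whether the same gain is possible with the whiteboard communication of \cite{CM25}.

\appendix

\section{The target rule}\label{ap:rule}
This appendix proves Proposition~\ref{prop:rule}. Constants in $\Ocal(\cdot)$ may depend on $\varepsilon$.

\subsection{Formal description}
\paragraph{Parameters.} Let $\kappa\in(0,1/8]$ be a constant, which depends only on $\varepsilon$ and is fixed in Claim~3. Put
\[
p=\ln(7200\,m)\ge8,\qquad\gamma=1/p,\qquad\delta=\kappa/\sqrt p,\qquad\eta_0=\delta\gamma,\qquad\eta_1=\kappa\gamma^2 .
\]
The \emph{tolerance} $\eta(\cdot)$ is a continuous nonincreasing function, equal to $\eta_0$ on $[0,50]$ and to $\eta_1$ on $[100,\infty)$.

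\paragraph{State.} The rule maintains a metric tree, called the \emph{work tree}, with two flows of value $m$: its ideal flow $x$ and a \emph{lazy flow} $y$. Their ratio $\rho=y/x$ is the \emph{density}. Each team has a \emph{token} on a leaf of the work tree, and $z_u$ is the number of tokens at or below $u$. On every leaf, one token is designated as the \emph{resident}. The other tokens are \emph{ordinary}. Initially the work tree is a single edge of length $1$.

\paragraph{Operations.} The work tree changes through three operations at a leaf $\ell$. Let $\lambda$ be the length of the edge of $\ell$.
\begin{itemize}[itemsep=0em]
\item An \emph{extension} lengthens this edge by at most $\gamma\lambda$.
\item A \emph{fork} attaches two edges to $\ell$. In the $j$-th fork, both have length $\min\{\gamma\lambda,2^{-j}\}$.
\item A \emph{deletion} removes the edge of $\ell$ and merges the two other edges at its junction.
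\end{itemize}
An extension or a fork is \emph{legal} if $x_\ell>1/1200$. A deletion is legal if $x_\ell\le1/1200$. Primes denote values after an operation, and $\Delta$ denotes the change. Each operation has three phases.
\begin{enumerate}
\item \textbf{Evacuation} (deletions only). The resident of $\ell$ moves to a leaf of the other branch of the junction, and becomes ordinary.
\item \textbf{Update.} The work tree is changed. In an extension or a fork, the tokens of $\ell$ \emph{ride} down to the new leaves. The flow $y$ is carried over to a flow $y^0$ on the new tree. In an extension the masses stay the same. In a fork, $y_\ell$ is split equally. In a deletion, $y_\ell$ is spread over the other branch in proportion to $x$. The new lazy flow $y'$ is a flow of value $m$ that minimizes
\begin{equation}\label{eq:lazy}
\int\Big[(y'_u)^{1+\gamma}+\big|G_u(y'_u)-G_u(y^0_u)\big|\Big]du,
\qquad G_u(a)=\int_0^a\eta\Big(\frac{t}{x'_u}\Big)(1+\gamma)\,t^\gamma\,dt .
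\end{equation}
A minimizer exists by compactness.
\item \textbf{Repairs}, as in \cite{CM26}. While some leaf has $z-y\ge3/2$, take an ordinary token there. Move it up until it reaches a junction with $z-y<3/2$. Then move it down to a leaf along edges with $z<y$.
\end{enumerate}

\paragraph{Tasks and targets.} We view the edges of $T$ as unit segments. Each point of the work tree has a \emph{location} in $T$, which never changes. The initial edge is located at $r$. New points have the same location as the leaf from which they grow, except in case (ii) below.

A node of $T$ is \emph{finished} if its whole subtree is open. Each leaf of the work tree has a \emph{task}, which is a list of unfinished siblings of $T$, of which only the first may be open. The subtrees of the nodes in the tasks are disjoint and contain all nodes that are not open. A leaf is located at the parent of its siblings, except that a leaf with task $(v)$ may be located anywhere on the edge above $v$, including at $v$. The initial task is $(r)$. The target of a resident is the first node that is not open in a depth-first traversal of its task.

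When the target of a resident is opened, we drop the first node of its task if that node is now finished. Suppose that the task becomes empty. If there is no other leaf, the game is over. Otherwise we extend the leaf $\ell$ as much as allowed, repeatedly, while $x_\ell>1/1200$, and then we delete it.

Next, while some leaf with at least two tokens is not located at a node that is yet to be opened, we apply one of the following to it.
\begin{enumerate}[label=(\roman*),itemsep=0em]
\item If its task is $(v_1,\dots,v_j)$ with $j\ge2$, fork it. One new leaf gets the task $(v_1)$ and the old resident. The other gets $(v_2,\dots,v_j)$ and the remaining tokens, one of which becomes its resident.
\item If its task is $(v)$ and it is located strictly above $v$, extend it. The new segment follows the edge of $T$ towards $v$ at unit speed, as far as allowed without passing $v$.
\item If its task is $(v)$ and it is located at $v$, replace the task by the unfinished children of $v$.
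\end{enumerate}
When none of these applies, the rule is \emph{at rest}. The target of an ordinary token is then the location of its leaf, which is also the target of the resident there.

Both loops terminate. In the first, $x_\ell\to0$ as the edge grows geometrically. In the second, there are at most $m$ leaves, and they advance through the finite known part of $T$. Note also that the location map is $1$-Lipschitz.

\paragraph{Labels and anchors.} A leaf is \emph{warm} if $\rho>2$ at some point of its path from the root. A team is restless if its token is on a warm leaf, and calm otherwise.

The remaining definitions serve only in the analysis. Let $\chi=\min\{1,(\rho-2)^+\}$, and put
\[
h(u)=U_u-30\,\delta\int_{\rm root}^u\chi .
\]
A point $u$ is \emph{exposed} if $h(u)>0$. On the path from the root to a leaf, $h$ is continuous and strictly decreasing, positive at the root, and nonpositive at the leaf. Its unique zero is the \emph{anchor} of the leaf and of the tokens on it. The anchors form an antichain, and the exposed points are those strictly above an anchor. The anchor of a calm team's token is its leaf. We will show that anchors move much less than tokens.

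\subsection{Analysis}
Claims 1 to 3 are proved together, by induction on the operations. A legal operation preserves the lower bound on $x$ in Claim~1. That bound gives Claims 2 and 3, and Claim~3 shows that the next operation is legal. Pointwise changes are considered only at points that exist both before and after the operation.

\paragraph*{Claim 1.} Every leaf has $x_\ell\ge1/7200=me^{-p}$. Consequently $e^{-1}\le x^\gamma\le e$, all leaves below a point $u$ are within distance $eU_u$ of it, and the shares $q$ along any path from the root satisfy $\sum(1-q)\le p$. The energy $E$ is nondecreasing and $\Ocal(mD)$, and the work tree has depth $\Ocal(D)$. Moreover:
\begin{enumerate}[label=(\alph*),itemsep=0em]
\item In every operation, $x\le7x'$ and $\Delta U\ge0$.
\item An extension or fork of length $t$ at $\ell$ has $x_\ell\,t=\Ocal(\Delta E)$. A deletion at a junction $u$ has $U_u=\Ocal(p\,\Delta E)$.
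\item Every antichain $\mathcal A$ satisfies $\sum_{v\in\mathcal A}x_v\,\Delta U_v=\Ocal(p\,\Delta E)$.
\item The sum of $\int|\Delta x|$ over all operations is $\Ocal(p^2mD)$.
\end{enumerate}

\begin{proof}
Consider an operation at $\ell$. For the old points, a fork of length $t$ is equivalent to an extension by $2^{-\gamma}t$. A deletion is the limit of an infinite extension. In each case, the resistances on the path to $\ell$ increase and the others do not change. So $x$ does not increase on this path. The voltage at the root increases by \eqref{eq:ohm}, and the voltage drop $\int x^\gamma$ along the path does not. Hence $\Delta U\ge0$ on the path. In a side branch that leaves the path at a junction $w$, voltages are multiplied by $U'_w/U_w\ge1$ and the flow by $(U'_w/U_w)^p$. In particular, no other leaf loses mass.

If $u$ is the top of the edge of $\ell$, then $x_\ell=(U_u/\lambda)^p$. So an extension or a fork divides the flow on this edge by at most $(1+\gamma)^p\le e$. By legality, the new leaves have mass at least $1/(2e\cdot1200)\ge1/7200$. In a deletion, every remaining point has a leaf below it of mass at least $1/7200\ge x_\ell/6$. This proves the lower bound on $x$, and (a). The bound on the shares follows from $1-q\le\ln(1/q)$.

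Some leaf has a nonempty task, and its depth in the work tree is at most $D+2$. So the root has voltage at most $e(D+2)$. This bounds the depth of the work tree. It also bounds $E$, which is $m$ times that voltage.

Let $w$ be a point on the path to $\ell$. On the old tree, consider the flow that equals $x'$ outside the part below $w$ and is optimal below $w$. Its energy is $E'-(x'_w)^{1+\gamma}\Delta R_w$, and this is at least $E$. Using \eqref{eq:ohm} and $x'_w\le x_w$, we get
\begin{equation}\label{eq:dE}
\Delta E\ \ge\ (x'_w)^{1+\gamma}\Delta R_w\ \ge\ x'_w\,\Delta U_w .
\end{equation}
Taking for $w$ the old leaf gives the first part of (b). For a deletion, let $q=x_\ell/x_u$. Then $\Delta R_u=((1-q)^{-\gamma}-1)R_u\ge\gamma qR_u$. By \eqref{eq:dE} and (a), $\Delta E\ge\gamma x_\ell U_u/49$, which gives the second part.

For a junction $w$ of the path, let $\sigma_w$ be the new ideal flow into its side branch. The bound on the shares gives $\sum_w\sigma_w/x'_w\le p+1$, where the extra $1$ is for the junction of a deleted leaf. By \eqref{eq:dE},
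\begin{equation}\label{eq:side}
\sum_w\sigma_w\,\Delta U_w\le(p+1)\Delta E .
\end{equation}
An antichain has at most one point on the path. Its points in the side branch at $w$ have total new flow at most $\sigma_w$, and each has $\Delta U\le\Delta U_w$. So (c) follows from (a), \eqref{eq:dE} and \eqref{eq:side}.

In that side branch, $\Delta x=x'(1-(U_w/U'_w)^p)\le p\,x'\Delta U_w/U'_w$ and $\int x'\le e\sigma_wU'_w$. By \eqref{eq:side}, the whole tree has $\int(\Delta x)^+=\Ocal(p^2\Delta E)$. Finally, $\int x$ starts at $m$ and stays nonnegative, and by (b) new points add $\Ocal(\Delta E)$ to it. So the decreases of $x$ exceed its increases by at most $\Ocal(mD)$ in total. This proves (d).
\end{proof}

\paragraph*{Claim 2.} (a) Everywhere, $y^\gamma\ge e^{-2}$ and $\rho\le600$. (b) The warm leaves have total ideal mass at most $(1800\kappa)^2m$. (c) Every exposed point has $\rho<6$.

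\begin{proof}
Let $\ell,\ell'$ be leaves below a point $u$, with $y_\ell>0$. Shifting a small mass from $\ell$ to $\ell'$ cannot decrease \eqref{eq:lazy}. Therefore
\begin{equation}\label{eq:equil}
\int_u^\ell(1-\eta(\rho))\,\rho^\gamma x^\gamma\ \le\ \int_u^{\ell'}(1+\eta(\rho))\,\rho^\gamma x^\gamma .
\end{equation}
Indeed, this is the first-order condition when $u$ is the junction of the two leaves, and adding a common initial path preserves it. It follows that $y>0$. Otherwise some junction would have exactly one branch with no flow, contradicting \eqref{eq:equil}.

The density at a junction is the average of the densities of its two child edges, weighted by their shares. So from any point there is a path to a leaf along which $\rho$ never decreases, and another along which it never increases.

(a) Consider a junction $u$ whose child edges have densities $\rho_1,\rho_2$ and shares $q,1-q$. Apply \eqref{eq:equil} with a nondecreasing path in the first branch and a nonincreasing path in the second. Both paths have $\int x^\gamma=U_u$, so
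\begin{equation}\label{eq:sib}
\frac{\rho_1}{\rho_2}\le\Big(\frac{1+\eta_0}{1-\eta_0}\Big)^p\le e^{3\delta}<2 .
\end{equation}
The same holds with the branches exchanged. Hence $\rho_u\le(2-q)\rho_1\le\rho_1/q$. Multiplying along a path gives $\rho\ge x/m\ge e^{-p}$, and thus $y^\gamma\ge e^{-2}$.

Now suppose that $\rho_1\ge200$. The tolerance is then $\eta_1$ on the whole first path, and \eqref{eq:equil} gives
\[
(1-\eta_1)\rho_1^\gamma\le\max\big\{(1+\eta_1)\rho_2^\gamma,\ (1+\eta_0)100^\gamma\big\}.
\]
The second term is less than the left-hand side, because $e^{3\delta}<2$. So $\rho_2\ge e^{-3\kappa\gamma}\rho_1\ge(1-\gamma)\rho_1$, and
\[
\rho_u\ge(1-\gamma(1-q))\rho_1\ge q^\gamma\rho_1 .
\]
Suppose that some point $v$ has $\rho_v>600$. By induction upwards, every point $u$ above $v$ has $\rho_u\ge600(x_v/x_u)^\gamma\ge600/e>200$. This is impossible, since $\rho=1$ on the top edge.

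(b) Choose a leaf $\ell$ with probability $x_\ell/m$. The densities of the successive edges on its path form a martingale that starts at $1$. By (a) and \eqref{eq:sib}, its conditional variance at a junction is
\[
q(1-q)(\rho_1-\rho_2)^2\le q(1-q)(1800\,\delta)^2 .
\]
By Claim~1, these variances sum to at most $(1800\delta)^2p=(1800\kappa)^2$ along every path. By Kolmogorov's maximal inequality, the martingale exceeds $2$ with at most this probability.

(c) Let $\rho_v\ge6$. Let $w$ be the lower end of the lowest edge above $v$ with $\rho<3$. Then $\rho\ge3$ between $w$ and $v$. Apply \eqref{eq:equil} at $w$. On the left, use the path through $v$ that is nondecreasing after $v$. On the right, use a nonincreasing path. This gives
\[
(1-\eta_0)\big[3^\gamma(U_w-U_v)+6^\gamma U_v\big]\le(1+\eta_0)3^\gamma U_w ,
\]
that is, $(1-\eta_0)(2^\gamma-1)U_v\le2\eta_0U_w$. Since $(1-\eta_0)(2^\gamma-1)\ge\gamma/2$, we get $U_w\ge U_v/(4\delta)$. The path from $w$ to $v$ has $\chi=1$, and its length is at least $(U_w-U_v)/e\ge U_v/(8e\delta)$. As $8e<30$, we conclude that $h(v)\le0$.
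\end{proof}

\paragraph*{Claim 3.} The repairs are well defined and terminate. A repair lowers $(z-y-1)^+$ by at least $1/2$ on its upward path and raises it nowhere. After every operation, $z\le11400\,x$. All operations are legal, and a deleted leaf holds only its resident. For a suitable $\kappa$, at most $\varepsilon m$ teams are restless.

\begin{proof}
A leaf with $z-y\ge3/2$ has an ordinary token. The upward path stops at a junction, because $z=y$ on the top edge. The other branch of that junction has $z<y$, and so it contains a path to a leaf with $z<y$ throughout. Before the move, $z-y-1\ge1/2$ on the upward path. After it, $z-y-1<0$ on the downward path. This proves the second assertion. The repairs terminate because each one lowers $\sum_\ell(z_\ell-y_\ell-1)^+$ by at least $1/2$.

After the repairs, Claims 1 and 2 give
\[
z_\ell<y_\ell+3/2\le600x_\ell+3/2\le11400\,x_\ell
\]
on every leaf, and the last bound extends to all points by summation. A leaf with $x_\ell\le1/1200$ therefore has $z_\ell<2$. So the operations in (i) and (ii) are legal, and a deleted leaf has a single token. The operations on a leaf with an empty task are legal by definition. By Claim~2(b), at most $11400(1800\kappa)^2m$ tokens are on warm leaves. We choose $\kappa$ so that this is at most $\varepsilon m$.
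\end{proof}

\paragraph*{Claim 4.} Summing over all operations,
\[
\sum\int|\Delta y|=\Ocal(p^2mD),\qquad\sum\int_{\rm exposed}(y-y')^+=\Ocal(p^{3/2}mD),
\]
where the second integral is over the points that are exposed before the operation.

\begin{proof}
We first show that the energy of $y^0$ exceeds that of $y$ by at most $\Ocal(\Delta E)$. For an extension or a fork of length $t$, the excess is at most $y_\ell^{1+\gamma}t$. This is $\Ocal(\Delta E)$ by Claims 1(b) and 2(a).

Consider the deletion of $\ell$ at a junction $u$. Removing the edge saves $\lambda y_\ell^{1+\gamma}=y_\ell U_u\rho_\ell^\gamma$. We have $y_\ell\le1/2$, and the other branch has ideal flow at least $1/7200$. So $y^0\le(600+3600)x$ in that branch. By convexity, its energy increases by at most $(1+\gamma)4200^\gamma y_\ell U_u$. Since $\rho_\ell^\gamma\ge1+\gamma\ln\rho_\ell$, the net increase is at most
\[
\gamma\,U_u\,x_\ell\,\rho_\ell\big(\Ocal(1)+\ln(1/\rho_\ell)\big)\le\Ocal(\gamma U_u)=\Ocal(\Delta E),
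\]
again by Claims 1(b) and 2(a).

Comparing $y'$ with $y^0$ in \eqref{eq:lazy} shows that $\int|G(y')-G(y^0)|$ is at most the energy of $y^0$ minus that of $y'$. The initial energy is at most $em$. Telescoping gives
\begin{equation}\label{eq:budget}
\sum\int|G(y')-G(y^0)|=\Ocal(mD).
\end{equation}
For $a\ge a'\ge0$ we have $a^{1+\gamma}-a'^{1+\gamma}\ge a^\gamma(a-a')$. With Claim~2(a), the integrand in \eqref{eq:budget} is thus at least $e^{-2}\eta_1|y'-y^0|$. Also, $y^0$ differs from $y$ only in deletions, where $\int|y^0-y|=\Ocal(U_u)=\Ocal(p\,\Delta E)$. Since $1/\eta_1=\Ocal(p^2)$, the first bound follows.

Now take a point that is exposed before the operation and has $y'<y$. By Claims 2(c) and 1(a), $y<6x\le42x'$. So the tolerance in the definition of $G$ equals $\eta_0$ on the whole interval $[y',y]$. Since $y^0\ge y$,
\[
G(y^0)-G(y')\ \ge\ G(y)-G(y')\ \ge\ e^{-2}\eta_0\,(y-y').
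\]
As $1/\eta_0=\Ocal(p^{3/2})$, the second bound follows from \eqref{eq:budget}.
\end{proof}

\paragraph*{Claim 5.} Rides have total length $\Ocal(mD)$. The tokens travel a total distance $\Ocal(p^2mD)$. Their anchors travel a total distance $\Ocal(p^{3/2}mD)$.

\begin{proof}
By Claims 1(b) and 3, rides have total length $\Ocal(mD)$ and evacuations have total length $\Ocal(pmD)$. The work tree has depth $\Ocal(D)$. So, both for tokens and for anchors, the total downward distance exceeds the total upward distance by at most $\Ocal(mD)$. It suffices to bound the latter.

\emph{Tokens.} Let $\Phi=\int(z-y-1)^+$, which is initially $0$. In phases 1 and 2, $\Phi$ increases by at most the length of the evacuation and of the rides, plus $\int|\Delta y|$. By Claim~3, a repair lowers $\Phi$ by at least half of its upward distance. Claim~4 now gives the bound $\Ocal(p^2mD)$.

\emph{Anchors in phase 1.} The anchor of a leaf is its nearest point in the subtree $\{h\ge0\}$, and this projection is $1$-Lipschitz. So evacuations move anchors by $\Ocal(pmD)$ in total.

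\emph{Anchors in phase 2.} Let $v$ be the anchor of a token just before the update. It lies on the path from the root to the token's new leaf. Along that path, the new function $h'$ decreases at rate at least $(x')^\gamma\ge1/e$. Since $h(v)=0$, the anchor moves by at most
\[
e\,|h'(v)-h(v)|\ \le\ e\,\Delta U_v+30e\,\delta\int_{\rm root}^v|\Delta\chi| .
\]
We sum this over the tokens. We still have $z=\Ocal(x)$ after phase 1, which moves at most one token. The anchors form an antichain, so the first terms sum to $\Ocal(p\,\Delta E)$ by Claim~1(c). The second terms sum to $\Ocal(\delta)\int x|\Delta\chi|$, and
\[
x|\Delta\chi|\le x|\rho'-\rho|=|\Delta y-\rho'\Delta x|\le|\Delta y|+600|\Delta x| .
\]
By Claims 1(d) and 4, all updates together move the anchors by $\Ocal(pmD+\delta p^2mD)=\Ocal(p^{3/2}mD)$.

\emph{Anchors in phase 3.} Let $\Phi^\circ$ be the integral of $(z-y-1)^+$ over the exposed points, which is initially $0$. An evacuation increases $\Phi^\circ$ by at most its length. In an update, a point that is exposed both before and after contributes at most $(y-y')^+$ to the increase. The newly exposed points contribute at most the integral of $z$ over them, and this integral is the downward distance travelled by the anchors in that update. By Claim~4 and the bounds above, the increases of $\Phi^\circ$ sum to $\Ocal(p^{3/2}mD)$.

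In a repair, the token's anchor moves up by the length of the exposed part of the token's upward path. By Claim~3, $\Phi^\circ$ drops by at least half of this length. So repairs move anchors upwards by $\Ocal(p^{3/2}mD)$ in total.
\end{proof}

\paragraph*{Claim 6.} $\Full\le2n+\Ocal(p^2mD)$ and $\Calm\le2n+\Ocal(p^{3/2}mD)$.

\begin{proof}
To each period during which a token is a resident, we associate a \emph{tour} in $T$. The tour starts at the token's location when it becomes a resident, and passes through its successive targets. If the task becomes empty, the tour ends at the token's location at that time. The targets come in depth-first order, so each downward edge of a tour leads to a new target. No node is the target of two residents, and each tour ends at or below its starting point. Hence all tours together have length at most $2n$.

Fix a team and two times at which the rule is at rest. We claim that the distance between its two targets is at most the sum of three terms:
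\begin{itemize}[itemsep=0em]
\item the length of its tours between the two times;
\item the length of its rides between the two times;
\item the distance in $T$ between the locations of its token at the two times.
\end{itemize}
If the token is a resident throughout, the first term suffices. Otherwise, we join each target to the location of the token at the same time. For an ordinary token the two coincide. For a resident at the first time, follow the rest of its tour, and then retrace its rides. For a resident at the second time, retrace its tour, and then follow its rides. This proves the inequality, because a resident moves only by riding.

The location map is $1$-Lipschitz, so the third term is at most the distance travelled by the token between the two times. If the team is calm at both times, its token coincides with its anchor at both. The third term is then also at most the distance travelled by the anchor. We sum over consecutive times for $\Full$, and over consecutive calm times for $\Calm$, and apply Claim~5.
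\end{proof}

Since $p=\Theta(\log(2m))$, Claims 3 and 6 prove Proposition~\ref{prop:rule}. \qed

\section{Proof of Lemma~\ref{lem:rises}}\label{ap:random}
An \emph{excursion} of size $\nu$ is a path with $\nu$ steps $+1$ and $\nu+1$ steps $-1$ that starts at $1$ and first hits $0$ at its last step. Excursions of size $\nu$ and binary trees with $\nu$ internal nodes are both counted by the Catalan number $C_\nu=\Theta(4^\nu\nu^{-3/2})$. We use four classical facts.
\begin{enumerate}[label=(F\arabic*),itemsep=0em]
\item Each arrangement of $\nu$ steps $+1$ and $\nu+1$ steps $-1$ has exactly one cyclic shift that is an excursion \cite{DM47}.
\item A uniform excursion of size $\nu$, rescaled by $2\nu$ in time and $\sqrt{2\nu}$ in space, converges in distribution for the uniform norm. The limit is the Brownian excursion, which is continuous on $[0,1]$ and positive on $(0,1)$ \cite{K76}.
\item The height of a uniform binary tree with $\nu$ internal nodes, divided by $\sqrt\nu$, converges in distribution to a positive and finite random variable \cite{FO82}.
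\item For an urn with $N$ balls of two colors, the colors of $j$ draws with and without replacement are at total variation distance $\Ocal(j/N)$ \cite{DF80}.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:rises}]
Let $N=k^2$. A binary tree with a marked node whose subtree has $\nu$ internal nodes is obtained by grafting that subtree on a leaf of a tree with $N-\nu$ internal nodes. For $\nu\le N/2$, the expected number of such nodes in $T$ is therefore
\[
(N-\nu+1)\,C_{N-\nu}\,C_\nu/C_N=\Omega(N\nu^{-3/2}).
\]
Summing over $s^2\le\nu\le2s^2$ gives $\Omega(k^2/s)$ nodes. It suffices to show that each of them contributes $\Omega(\delta^{-2})$ to $G(s)$ in expectation.

Condition on the position of such a node $v$, on $\nu$, and on the tree outside $T_v$. Then $T_v$ is uniform. The algorithm is deterministic, so the first $i$ steps of $Z_v$ determine which node of $T_v$ comes next in the list. Hence $Z_v$ determines $T_v$. There are as many trees as excursions, so $Z_v$ is a uniform excursion. The same argument applies to the root, and (F2) then gives the convergence of $\max Z_r/k$ used in Section~\ref{sec:lb}.

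Choose a window of $3b$ cyclically consecutive indices with a uniformly random start. As $k\to\infty$, we have $b\to\infty$ and $b/\nu\to0$, uniformly in $s$ and $\nu$. By (F1), the steps in the window are drawn without replacement from $\nu$ steps $+1$ and $\nu+1$ steps $-1$. By (F4) and Donsker's theorem, their partial sums, rescaled by $b$ in time and $\delta s$ in space, converge to a standard Brownian motion $\beta$ on $[0,3]$. Let
\[
p_0=\Pbb\Big(\min_{[2,3]}\beta-\max_{[0,1]}\beta>1\Big)>0 .
\]
With probability at least $p_0-o(1)$, the window lies in $\{1,\dots,2\nu\}$ and satisfies the displayed inequality in the definition of a rise.

By (F2) and (F3), we can choose an absolute constant $A$ such that, with probability at least $1-p_0/2$, the node $v$ is $s$-typical and $Z_v\ge s/A$ on the window. So for large $k$ the window is a rise with probability at least $p_0/3$. The expected number of indices at which a rise starts is thus at least $2s^2p_0/3$. Picking disjoint rises greedily from left to right keeps at least a fraction $1/(3b)$ of them. This gives $\Omega(s^2/b)=\Omega(\delta^{-2})$ disjoint rises in expectation, as required.
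\end{proof}

\begin{thebibliography}{99}
\bibitem{BCR23} S. Bubeck, C. Coester and Y. Rabani. The randomized $k$-server conjecture is false! STOC 2023.
\bibitem{C24} R. Cosson. Breaking the $k/\log k$ barrier in collective tree exploration via tree-mining. SODA 2024.
\bibitem{CHMV26} R. Cosson, Y. Huang, M. Mitzenmacher and A. Vakilian. Collective tree exploration with predictions. arXiv:2611.17482, 2026.
\bibitem{CM24} R. Cosson and L. Massoulié. Collective tree exploration via potential function method. ITCS 2024.
\bibitem{CM25} R. Cosson and L. Massoulié. Asynchronous collective tree exploration: communication meets randomness. arXiv:2507.15658, 2025.
\bibitem{CM26} R. Cosson and L. Massoulié. Polylogarithmic collective tree exploration. arXiv:2609.26789, 2026.
\bibitem{DF80} P. Diaconis and D. Freedman. Finite exchangeable sequences. \emph{Annals of Probability} 8, 1980.
\bibitem{DMNSS20} Y. Disser, F. Mousset, A. Noever, N. \v{S}kori\'c and A. Steger. A general lower bound for collaborative tree exploration. \emph{Theoretical Computer Science} 811, 2020.
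\bibitem{DM47} A. Dvoretzky and Th. Motzkin. A problem of arrangements. \emph{Duke Mathematical Journal} 14, 1947.
\bibitem{DLS07} M. Dynia, J. {\L}opusza\'nski and C. Schindelhauer. Why robots need maps. SIROCCO 2007.
\bibitem{FO82} P. Flajolet and A. Odlyzko. The average height of binary trees and other simple trees. \emph{Journal of Computer and System Sciences} 25, 1982.
\bibitem{FGKP06} P. Fraigniaud, L. G\k{a}sieniec, D. R. Kowalski and A. Pelc. Collective tree exploration. \emph{Networks} 48, 2006.
\bibitem{K76} W. D. Kaigh. An invariance principle for random walk conditioned by a late return to zero. \emph{Annals of Probability} 4, 1976.
\bibitem{N13} A. Neyman. The maximal variation of martingales of probabilities and repeated games with incomplete information. \emph{Journal of Theoretical Probability} 26, 2013.
\bibitem{OS12} C. Ortolf and C. Schindelhauer. Online multi-robot exploration of grid graphs with rectangular obstacles. SPAA 2012.
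\bibitem{R04} L. C. G. Rogers. Why is the effect of proportional transaction costs $O(\delta^{2/3})$? In \emph{Mathematics of Finance}, Contemporary Mathematics 351, 2004.
\end{thebibliography}

\end{document}
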